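\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{thmA}{Theorem}
\newtheorem{defA}[thmA]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{ddef}[subsubsection]{Definition}
\newtheorem{ex}[subsubsection]{Example}

\newcommand{\soc}{\mathrm{soc}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\repdim}{\operatorname{rep.dim}}
\newcommand{\gldim}{\operatorname{gl.dim}}
\newcommand{\scJ}{\mathscr{J}}
\newcommand{\scA}{\mathscr{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
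\newcommand{\cO}{\mathcal{O}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\mk}{\Bbbk}
\newcommand{\mP}{\mathbb{P}}

\title{Representation dimension and Loewy length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the representation dimension of an Artin algebra is bounded in terms of its Loewy length alone. For Loewy length $\ell\ge 3$ our bound is $\ell(\ell+1)/2-1$. The proof runs the Auslander-Dlab-Ringel procedure repeatedly, in a relative form, and gives rise to systems of ideals which need not consist of powers of the radical. We also construct algebras of Loewy length $\ell$ and representation dimension at least $2\ell-1$, so the bound is optimal for radical cube zero. In contrast, representation dimension is unbounded on algebras of global dimension at most three.
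\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Auslander}, Auslander defined the {\em representation dimension} of an Artin algebra $R$ as the least global dimension of $\End_R(M)$, for $M$ a generator-cogenerator. He also found a generator whose endomorphism algebra has global dimension at most the Loewy length $\ell$ of $R$, namely the sum of the quotients of $R$ by the powers of its radical. This endomorphism algebra was shown to be quasi-hereditary in \cite{DR}, and is now called the {\em Auslander-Dlab-Ringel} (ADR) algebra. If $R$ is self-injective, the generator is a cogenerator, so $\repdim R\le\ell$. Auslander also proved that $\repdim R\le 3$ when $\ell\le 2$.

For other algebras the injective modules have to be added, and Auslander's argument breaks down. Finiteness of the representation dimension was only established thirty years later, by Iyama in \cite{Iyama}, see also \cite{Ringel}. The resulting estimates involve the length of a module, and grow with the size of $R$ when $\ell$ is fixed. Lower bounds were obtained by Rouquier \cite{RouquierExt}, Krause and Kussin \cite{KK} and Oppermann \cite{Oppermann}. These are derived from invariants, such as the dimension of the derived category, which are controlled both by $\ell$ and by $\gldim R$, and they never exceed $\ell+1$ or $\gldim R+2$. This left open whether the representation dimension itself is bounded by a function of the Loewy length, or by a function of the global dimension. To our knowledge, the first question was open already for $\ell=3$.

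In this paper we answer the first question positively and the second negatively. Our construction is related to the observation of Coulembier in \cite{Coulembier} that the ADR procedure does not depend on the powers of the radical, and can be applied to any {\em semisimple system of ideals}. He used this freedom to describe Ringel duals. We join the projective modules to the injective ones through a sequence of intermediate modules. The sequence is divided into $\ell-2$ stages, and each stage gives rise to its own system of ideals.

We now give precise statements. Let $\scJ$ be the radical of $R$, let $D$ be the standard duality, and write $\soc_bX$ for the largest submodule of $X$ annihilated by $\scJ^b$.

\begin{defA}\label{DefIntro}
Set $\cC:=\add\big(R/\scJ^2\oplus\bigoplus_{b=1}^{\ell}\soc_bDR\big)$. An $R$-module $K$ is $b$-saturated if $\soc_bK\in\cC$.
\end{defA}

All modules are $1$-saturated, and the $\ell$-saturated ones are those in $\cC$. We construct a generator-cogenerator for which a bounded number of relative syzygies turns any $b$-saturated module into a $(b+1)$-saturated one. This leads to our main result.

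\begin{thmA}\label{Main1}
Every Artin algebra $R$ of Loewy length $\ell\ge3$ satisfies
$$\repdim R\;\le\;\frac{\ell(\ell+1)}{2}-1.$$
If the regular module $R_R$ is rigid, then $\repdim R\le 2\ell-1$.
\end{thmA}

The proof does not use \cite{Iyama}, so it also gives a new proof of finiteness. The next theorem limits the possible improvements.

\begin{thmA}\label{Main2}
Consider finite dimensional algebras over an infinite field.
\begin{enumerate}[(i)]
\item For every $\ell\ge2$, there is an algebra of Loewy length $\ell$ and representation dimension at least $2\ell-1$.
\item For every $n\ge1$, there is an algebra of global dimension at most $3$ and representation dimension at least $n$.
\end{enumerate}
\end{thmA}

In particular, the largest representation dimension of an algebra with radical cube zero is exactly $5$. We do not determine the optimal bound for $\ell\ge4$, and we do not decide whether there is a bound for algebras of global dimension two.

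Section~\ref{SecPrel} collects background on approximations and systems of ideals. Saturated modules are studied in Section~\ref{SecSat}. In Section~\ref{SecSys}, we attach a system of ideals to each degree of saturation and realise it by $R$-modules. These modules are assembled into a generator-cogenerator in Section~\ref{SecGen}, and Theorem~\ref{Main1} is deduced in Section~\ref{SecMain}. The examples which prove Theorem~\ref{Main2} are given in Section~\ref{SecEx}.

\section{Preliminaries}\label{SecPrel}

Throughout, $R$ is an Artin algebra with radical $\scJ$ and Loewy length $\ell$. Modules are finitely generated right modules. We write $\add X$ for the category of direct summands of finite direct sums of copies of $X$. A morphism {\em factors through} a subcategory if it factors through one of its objects.

\subsection{Socles}
We have $\soc_bX=\{x\in X\,|\,x\scJ^b=0\}$. The module $\soc_bDR$ is an injective cogenerator for $R/\scJ^b$. By $\soc_bR$ we always mean $\soc_b(R_R)$, which is a two-sided ideal. The module $R_R$ is {\bf rigid} if $\soc_bR=\scJ^{\ell-b}$ for $0\le b\le\ell$.

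\subsection{Approximations}

\subsubsection{}\label{DefApp}
A {\bf right $\add X$-approximation} of $K$ is a morphism $X'\to K$, with $X'\in\add X$, through which every morphism $X\to K$ factors. Left approximations are defined dually. Both always exist. There is a minimal right approximation, which is a direct summand of every other one. The inclusion of its kernel is a radical morphism, that is, it lies in the Jacobson radical of the module category.

For a generator-cogenerator $M$, we denote the minimal right $\add M$-approximation of $K$ and its kernel by
$$0\to\Omega K\to M_K\to K\to0.$$
This sequence stays exact under $\Hom_R(G,-)$, for all $G\in\add M$. The following criterion is due to Auslander, see \cite{Auslander} or \cite[Lemma~2.1]{EHIS}.

\begin{lemma}\label{LemAus}
For $r\ge0$, we have $\gldim\End_R(M)\le r+2$ if and only if $\Omega^rK\in\add M$ for all modules $K$.
\end{lemma}

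\begin{lemma}\label{LemRad}
Let $t$ be a subfunctor of the identity functor on $R$-modules. Consider a module $P$ and $p\in P$ with $P=pR+t(P)$. Assume that for each $r\in R$ some endomorphism of $P$ sends $p$ to $pr$.
\begin{enumerate}[(i)]
\item The set $\fk:=\{x\in R\,|\,px\in t(P)\}$ is a two-sided ideal, and $P/t(P)\simeq R/\fk$.
\item For $Q\in\add P$ and a radical morphism $\psi:P\to Q$, we have $\psi(p)\in Q\scJ+t(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Endomorphisms preserve $t(P)$, so $px\in t(P)$ implies $prx\in t(P)$. This gives (i). By assumption, the ring morphism $\End_R(P)\to\End_R(R/\fk)=R/\fk$ is surjective. It therefore sends the radical into the radical, which proves (ii) for $Q=P$. The general case follows by writing $Q$ as a direct summand of some $P^{\oplus m}$.
\end{proof}

\subsection{Systems of ideals}

\subsubsection{}
Following \cite{Coulembier}, a {\bf $d$-system} $\II$ is a family of two-sided ideals $I_{ij}$, for $1\le i,j\le d+1$, with $I_{ij}I_{jk}\subset I_{ik}$, and with $I_{ij}=R$ whenever $i\ge j$. It is {\bf semisimple} if all rings $R/I_{i,i+1}$ are semisimple. Matrix multiplication makes
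$$\scA(R,\II):=\bigoplus_{1\le i,j\le d}I_{ij}/I_{i,d+1}$$
into a ring. For a semisimple system in a finite dimensional algebra, $\scA(R,\II)$ is quasi-hereditary by \cite[Section~5]{Coulembier}.

\begin{ex}\label{ExChain}
Take two-sided ideals $R=\fk_0\supset\fk_1\supset\cdots\supset\fk_d$ with $\scJ\fk_{a-1}\subset\fk_a$. Then
$$I_{ij}:=\{x\in R\,|\,x\fk_{d+1-j}\subset\fk_{d+1-i}\}$$
defines a semisimple $d$-system, and evaluation at $1$ gives
$$\End_R\Big(\bigoplus_{a=1}^dR/\fk_a\Big)\;\simeq\;\scA(R,\II).$$
For $d=\ell$ and $\fk_a=\scJ^a$, this is the ADR algebra.
\end{ex}

\section{Saturated modules}\label{SecSat}

In Sections~\ref{SecSat} to~\ref{SecMain} we assume that $\ell\ge3$.

\subsection{The category $\cC$}
The category $\cC$ of Definition~\ref{DefIntro} contains all semisimple modules and all injective $R/\scJ^b$-modules. It is closed under the functors $\soc_b$. Apart from the extra summand $R/\scJ^2$, the following lemma is the dual of Auslander's argument in \cite{Auslander}.

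\begin{lemma}\label{LemC}
Let $1\le b\le\ell$ and $U\scJ^b=0$. There is an exact sequence
$$0\to U\to C\to Z\to0$$
in which $U\to C$ is a left $\cC$-approximation, $C\scJ^b=0$ and $Z\scJ^{b-1}=0$.
\end{lemma}
\begin{proof}
We can assume that $U$ is indecomposable. If $U\in\cC$ we take $C=U$. So assume that $U\notin\cC$, which forces $b\ge2$.

Let $\cC'$ consist of the objects of $\cC$ annihilated by $\scJ^{b-1}$, and let $U\to C'$ be a left $\cC'$-approximation. Its kernel is $U\scJ^{b-1}$, because $\cC'$ contains $\soc_{b-1}DR$. Let $E$ be the injective hull over $R/\scJ^b$ of the semisimple module $U\scJ^{b-1}$, and extend the inclusion to a morphism $U\to E$. Then $U\to C:=E\oplus C'$ is injective. The submodule $C\scJ^{b-1}$ lies in $\soc_1E$, which is the image of $U\scJ^{b-1}$. Hence $Z\scJ^{b-1}=0$.

Now consider a morphism from $U$ to an indecomposable object of $\cC$. If the target is in $\cC'$, the morphism factors through $C'$. If the target is a summand of $\soc_cDR$ with $c\ge b$, the image lies in an injective $R/\scJ^b$-submodule, so the morphism extends to $C$. In the remaining case, $b=2$ and the target is a projective $R/\scJ^2$-module. The morphism is then not surjective, since $U\notin\cC$. Its image is thus semisimple, and it factors through $C'$.
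\end{proof}

\subsection{Saturation}
We denote by $\cG_b$ the category of $b$-saturated modules. It is closed under direct sums and summands, and $\cC\subset\cG_{b+1}\subset\cG_b$. Every module is in $\cG_1$.

\begin{lemma}\label{LemG}
We have $K\in\cG_b$ if and only if every morphism $U\to K$ with $U\scJ^b=0$ factors through $\cC$.
\end{lemma}
\begin{proof}
Any such morphism factors through $\soc_bK$, which gives one implication. If the inclusion of $\soc_bK$ factors through $C\in\cC$, then applying $\soc_b$ shows that $\soc_bK$ is a direct summand of $\soc_bC\in\cC$.
\end{proof}

\subsubsection{}
For a module $Y$, apply Lemma~\ref{LemC} to $U=\soc_bY$. We define $Y^{(b)}$ as the pushout of $Y\leftarrow U\to C$. It contains $Y$ and $C$ as submodules, with sum $Y^{(b)}$ and intersection $U$.

\begin{lemma}\label{LemSat}
Let $1\le b\le \ell$.
\begin{enumerate}[(i)]
\item We have $\soc_bY^{(b)}=C$. In particular $Y^{(b)}\in\cG_b$ and $Y^{(b)}/\soc_bY^{(b)}\simeq Y/\soc_bY$.
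\item The module $Y^{(b)}/Y$ is annihilated by $\scJ^{b-1}$.
\item A morphism $Y\to K$ extends to $Y^{(b)}$ if and only if its restriction to $\soc_bY$ factors through $\cC$. This is always the case when $K\in\cG_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $y\in Y$ and $c\in C$. Since $C\scJ^b=0$, the element $y+c$ is annihilated by $\scJ^b$ if and only if $y\in U$. This proves (i). Part (ii) holds since $Y^{(b)}/Y\simeq Z$. Part (iii) follows from the universal property of the pushout and Lemma~\ref{LemG}.
\end{proof}

\subsection{Passing to kernels}
The drop in Loewy length from $U$ to $Z$ in Lemma~\ref{LemC} is what allows the degree of saturation to grow.

\begin{lemma}\label{LemKer}
Let $1\le b<\ell$ and $K\in\cG_b$. Consider an exact sequence
$$0\to K'\xrightarrow{\iota}N\xrightarrow{\pi}K\to0$$
which stays exact under $\Hom_R(C,-)$ for all $C\in\cC$. Let $f:U\to K'$ be a morphism with $U\scJ^{b+1}=0$. If $\iota f$ factors through $\cC$, then so does $f$. In particular, for $c\le b+1$, if $N\in\cG_c$ then $K'\in\cG_c$.
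\end{lemma}
\begin{proof}
Take $0\to U\to C\xrightarrow{q}Z\to0$ from Lemma~\ref{LemC}, so that $Z\scJ^b=0$. By assumption, $\iota f$ extends to $g:C\to N$. As $\pi g$ vanishes on $U$, we have $\pi g=hq$ for some $h:Z\to K$. By Lemma~\ref{LemG}, $h$ factors through $\cC$. Hence $h=\pi h'$ for some $h':Z\to N$. Now $g-h'q$ takes values in $K'$ and extends $f$. The last assertion follows from Lemma~\ref{LemG}.
\end{proof}

\section{The systems of ideals}\label{SecSys}

In this section we fix $1\le b\le\ell-2$.

\subsection{The functor $t_b$}

\begin{ddef}
For a module $K$, let $t_b(K)$ be the set of $y\in K$ for which the morphism
$$\soc_{b+1}R\to K,\qquad u\mapsto yu,$$
factors through $\cC$.
\end{ddef}

\subsubsection{}\label{PropT}
The set $t_b(K)$ is closed under addition. It is a submodule, because left multiplication by any $r\in R$ is an endomorphism of $\soc_{b+1}R$. So $t_b$ is a subfunctor of the identity. By Lemma~\ref{LemSat}(iii), we have $y\in t_b(K)$ if and only if some morphism $R^{(b+1)}\to K$ sends $1$ to $y$. In particular,
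$$t_b(K)=K\qquad\mbox{for }K\in\cG_{b+1}.$$

\begin{ddef}
A module $K$ has {\bf type $(b,a)$}, for $a\ge0$, if $K\in\cG_b$ and $K\scJ^a\subset t_b(K)$. We let $d_b$ be the least $a$ such that all modules in $\cG_b$ have type $(b,a)$.
\end{ddef}

\begin{lemma}\label{LemD}
We have $d_b\le\ell-b$ and $d_1\le\ell-2$. If $R_R$ is rigid, then $d_b\le1$.
\end{lemma}
\begin{proof}
Assume that $\scJ^a\,\soc_{b+1}R\subset\soc_bR$, and take $K\in\cG_b$, $y\in K$ and $x\in\scJ^a$. The image of $\soc_{b+1}R$ under $u\mapsto yxu$ lies in $\soc_bK\in\cC$. So $yx\in t_b(K)$, and $d_b\le a$. The assumption always holds for $a=\ell-b$, and it holds for $a=1$ if $R_R$ is rigid.

Finally, for $y\in K\scJ^{\ell-2}$ the morphism $R\to K$, $1\mapsto y$, factors through $R/\scJ^2\in\cC$. Hence $d_1\le\ell-2$.
\end{proof}

\subsection{The modules $P_{b,a}$}
The following modules play the role which $R/\scJ^a$ has in the ADR procedure. Instead of setting $\scJ^a$ to zero, we force it into $t_b$.

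\begin{prop}\label{PropP}
For $0\le a\le\ell$ there is a module $P=P_{b,a}$ of type $(b,a)$, with an element $p=p_{b,a}$, such that:
\begin{enumerate}[(i)]
\item $P=pR+t_b(P)$;
\item $P/pR$ is annihilated by $\scJ^b$;
\item if $K\in\cG_b$ and $y\in K$ satisfies $y\scJ^a\subset t_b(K)$, then some morphism $P\to K$ sends $p$ to $y$.
\end{enumerate}
For $a=0$ we can, and will, take $P=R^{(b+1)}$ and $p=1$.
\end{prop}
\begin{proof}
Set $T:=R^{(b+1)}$. The case $a=0$ follows from Lemma~\ref{LemSat} and~\ref{PropT}. For $a>0$, choose generators $x_1,\ldots,x_m$ of the right ideal $\scJ^a$, and write $1_i$ for the element $1$ in the $i$th summand of $T^{\oplus m}$. We define
$$P':=(R\oplus T^{\oplus m})\Big/\sum_{i=1}^m(x_i,-1_i)R\qquad\mbox{and}\qquad P:=(P')^{(b)},$$
and let $p$ be the class of $(1,0)$. Then $P\in\cG_b$, and $P=P'+C$ with $C\in\cC$ and $C\scJ^b=0$.

Since $T$ and $C$ are in $\cG_{b+1}$, their images in $P$ lie in $t_b(P)$. This proves (i). It also shows that $px_i\in t_b(P)$ for all $i$. Hence $p\scJ^a\subset t_b(P)$, and $P$ has type $(b,a)$.

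The module $P'/pR\simeq(T/R)^{\oplus m}$ is annihilated by $\scJ^b$, by Lemma~\ref{LemSat}(ii). Therefore $P\scJ^b=P'\scJ^b\subset pR$, which is (ii).

For (iii), we use~\ref{PropT} to choose morphisms $T\to K$ with $1\mapsto yx_i$. Together with $R\to K$, $1\mapsto y$, these define a morphism $P'\to K$. It extends to $P$ by Lemma~\ref{LemSat}(iii).
\end{proof}

\subsection{The system $\II^b$}

\subsubsection{}\label{DefK}
Since $P_{b,a}$ has type $(b,a)$, Proposition~\ref{PropP}(iii) shows that each of its elements is the image of $p_{b,a}$ under an endomorphism. So Lemma~\ref{LemRad} applies to $P_{b,a}$ and $t_b$. We obtain two-sided ideals $\fk_a\supset\scJ^a$, depending on $b$, with
$$P_{b,a}/t_b(P_{b,a})\;\simeq\;R/\fk_a.$$

\begin{prop}\label{PropSys}
The ideals $\fk_0,\ldots,\fk_\ell$ form a chain as in Example~\ref{ExChain}. For the corresponding semisimple system $\II^b$, the functor $K\mapsto K/t_b(K)$ induces a surjection
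$$\End_R\Big(\bigoplus_{a=1}^\ell P_{b,a}\Big)\;\twoheadrightarrow\;\scA(R,\II^b).$$
\end{prop}
\begin{proof}
Take $x\in R$ and $0\le a,a'\le\ell$. If $x\scJ^a\subset\fk_{a'}$, then Proposition~\ref{PropP}(iii) gives a morphism $P_{b,a}\to P_{b,a'}$ with $p_{b,a}\mapsto p_{b,a'}x$. As it respects $t_b$, we find $x\fk_a\subset\fk_{a'}$. Taking $x=1$ and $a\ge a'$ shows that the ideals decrease. Taking $x\in\scJ$ and $a'=a+1$ gives $\scJ\fk_a\subset\fk_{a+1}$. Finally, every morphism $R/\fk_a\to R/\fk_{a'}$ is left multiplication by some $x$ with $x\scJ^a\subset x\fk_a\subset\fk_{a'}$, so it lifts.
\end{proof}

\section{The generator-cogenerator $M$}\label{SecGen}

\subsection{Definition}

\subsubsection{}\label{DefM}
We set
$$M\;:=\;R\;\oplus\;R/\scJ^2\;\oplus\;\bigoplus_{b=1}^\ell\soc_bDR\;\oplus\;\bigoplus_{b=1}^{\ell-2}\bigoplus_{a=0}^{\ell}P_{b,a}.$$
This is a generator-cogenerator with $\cC\subset\add M$. The notation $M_K$ and $\Omega K$ from~\ref{DefApp} now refers to this module.

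For $1\le b\le\ell-2$ and $0\le a\le\ell$, let $\cM_{b,a}$ be the additive closure of
\begin{itemize}
\item the objects of $\cC$,
\item the modules $P_{b,a'}$ with $a'\le a$,
\item the modules $P_{c,a'}$ with $c>b$.
\end{itemize}
By Proposition~\ref{PropP} and~\ref{PropT}, all objects of $\cM_{b,a}$ have type $(b,a)$. Moreover, $\cM_{b,0}\subset\cG_{b+1}$.

\begin{lemma}\label{LemApp}
If $K$ has type $(b,a)$, then every morphism $M\to K$ factors through $\cM_{b,a}$. Consequently, $M_K\in\cM_{b,a}$.
\end{lemma}
\begin{proof}
It suffices to treat a morphism $\phi:Y\to K$, where $(Y,y)$ is one of the pairs
$$(R,1),\qquad(P_{b,a'},p_{b,a'})\;\mbox{ with }a'>a,\qquad(P_{c,a'},p_{c,a'})\;\mbox{ with }c<b.$$
In each case there is a morphism $\alpha:Y\to P_{b,a}$ with $\alpha(y)=p_{b,a}$. This is clear for the first pair, and follows from Proposition~\ref{PropP}(iii) for the others. For the third pair we use that $P_{b,a}\in\cG_{c+1}$, so that $t_c(P_{b,a})=P_{b,a}$. Since $K$ has type $(b,a)$, there is also a morphism $\beta:P_{b,a}\to K$ with $\beta(p_{b,a})=\phi(y)$.

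The difference $\phi-\beta\alpha$ factors through $Y/yR$, which is annihilated by $\scJ^b$ by Proposition~\ref{PropP}(ii). By Lemma~\ref{LemG}, it factors through $\cC$. So $\phi$ factors through $\cM_{b,a}$. A right $\cM_{b,a}$-approximation of $K$ is therefore a right $\add M$-approximation, and $M_K$ is a direct summand of its source.
\end{proof}

\subsection{Relative syzygies}
Part (i) of the next proposition resembles the inductive step of the ADR procedure for the system $\II^b$. Part (ii) passes from one stage to the next. Discarding the summands of $M$ one class at a time is also the idea behind the chains of subcategories used by Iyama, see \cite{Iyama, Ringel}.

\begin{prop}\label{PropStep}
Let $K$ have type $(b,a)$, with $1\le b\le\ell-2$ and $0\le a\le\ell$.
\begin{enumerate}[(i)]
\item If $a>0$, then $\Omega K$ has type $(b,a-1)$.
\item If $a=0$, then $\Omega K\in\cG_{b+1}$.
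\end{enumerate}
\end{prop}
\begin{proof}
We have $M_K\in\cM_{b,a}$ by Lemma~\ref{LemApp}. If $a=0$, then $M_K\in\cG_{b+1}$, so (ii) follows from Lemma~\ref{LemKer}.

Now let $a>0$. Lemma~\ref{LemKer} shows that $\Omega K\in\cG_b$. Applied to $U=\soc_{b+1}R$, it also gives
\begin{equation}\label{EqT}
t_b(\Omega K)\;=\;\Omega K\cap t_b(M_K).
\end{equation}
Since $M_K$ has type $(b,a)$, it follows that $\Omega K$ has type $(b,a)$ as well.

Write $M_K=Q\oplus N$ with $Q\in\add P_{b,a}$ and $N\in\cM_{b,a-1}$. Take $y=y_Q+y_N$ in $\Omega K$. By Proposition~\ref{PropP}(iii), there is a morphism $P_{b,a}\to\Omega K$ with $p_{b,a}\mapsto y$. Its composition with $\Omega K\to M_K\to Q$ is radical, by minimality of the approximation. By~\ref{DefK} and Lemma~\ref{LemRad}(ii), we find $y_Q\in Q\scJ+t_b(Q)$. Hence
$$y\scJ^{a-1}\;\subset\;Q\scJ^a+t_b(Q)+N\scJ^{a-1}\;\subset\;t_b(M_K).$$
By~\eqref{EqT}, we have $y\scJ^{a-1}\subset t_b(\Omega K)$. This proves (i).
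\end{proof}

\begin{prop}\label{PropLast}
If $K\in\cG_{\ell-1}$, then $\Omega K\in\cC$.
\end{prop}
\begin{proof}
Injective summands of $K$ do not contribute to $\Omega K$, so we assume there are none. The module $K$ has type $(\ell-2,0)$. Hence $\Omega K\in\cG_{\ell-1}$ by Proposition~\ref{PropStep}(ii), and it suffices to show that $\scJ^{\ell-1}$ annihilates $\Omega K$.

Set $T:=R^{(\ell-1)}=P_{\ell-2,0}$. By Lemma~\ref{LemApp}, every morphism $M\to K$ factors through the additive closure of $T$ and $\cC$. As $\ell\ge3$, an indecomposable object $I$ of $\cC$ with $I\scJ^{\ell-1}\not=0$ is injective. A morphism $I\to K$ is not a monomorphism, so it vanishes on the simple module $\soc_1I=I\scJ^{\ell-1}$. It therefore factors through $\soc_{\ell-1}K\in\cC$. We conclude that
$$M_K=Q\oplus N,\qquad\mbox{with }Q\in\add T\mbox{ and }N\scJ^{\ell-1}=0.$$

By Lemma~\ref{LemSat}, the hypotheses of Lemma~\ref{LemRad} hold for $P=T$, $p=1$ and $t=\soc_{\ell-1}$. Take $y=y_Q+y_N$ in $\Omega K$. Since $\Omega K\in\cG_{\ell-1}$, there is a morphism $T\to\Omega K$ with $1\mapsto y$. Its composition with $\Omega K\to M_K\to Q$ is radical, so
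$$y_Q\;\in\;Q\scJ+\soc_{\ell-1}Q\;=\;\soc_{\ell-1}Q.$$
Hence $y\scJ^{\ell-1}=0$.
\end{proof}

\section{Main results}\label{SecMain}

\subsection{Statement of results}
Theorem~\ref{Main1} is a consequence of the following more precise estimate.

\begin{thm}\label{ThmMain}
For an Artin algebra $R$ of Loewy length $\ell\ge3$, the generator-cogenerator $M$ of~\ref{DefM} satisfies
$$\gldim\End_R(M)\;\le\;\ell+1+\sum_{b=1}^{\ell-2}d_b.$$
\end{thm}

\begin{rem}
The quadratic term in Theorem~\ref{Main1} comes from the numbers $d_b$. It arises because left multiplication by $\scJ$ need not lower the socle filtration of $R_R$. Failure of rigidity is also what makes the Ringel dual of an ADR algebra differ from an ADR algebra in \cite{CE, Coulembier}.
\end{rem}

\subsection{Proofs of results}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
For $1\le b\le\ell-2$, every module in $\cG_b$ has type $(b,d_b)$. By Proposition~\ref{PropStep}, the operation $\Omega^{d_b+1}$ thus sends $\cG_b$ into $\cG_{b+1}$. By Proposition~\ref{PropLast}, $\Omega$ sends $\cG_{\ell-1}$ into $\cC\subset\add M$. Since every module $K$ is in $\cG_1$, we obtain $\Omega^rK\in\add M$ for
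$$r\;=\;1+\sum_{b=1}^{\ell-2}(d_b+1)\;=\;\ell-1+\sum_{b=1}^{\ell-2}d_b.$$
We conclude by Lemma~\ref{LemAus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
By Lemma~\ref{LemD}, we have
$$\sum_{b=1}^{\ell-2}d_b\;\le\;\sum_{b=1}^{\ell-2}(\ell-b)-1\;=\;\frac{\ell(\ell-1)}{2}-2,$$
and the sum is at most $\ell-2$ if $R_R$ is rigid. Both claims now follow from Theorem~\ref{ThmMain}.
\end{proof}

\section{Examples}\label{SecEx}

In this section we prove Theorem~\ref{Main2}, over an infinite field $\mk$. In both examples we arrange that a complicated algebra acts on a module which is the sum of a projective and an injective one. Such a module lies in $\add M$ for every generator-cogenerator $M$.

\subsection{Point modules}

\subsubsection{}\label{DefB}
For $n\ge1$, let $S_m$ be the space of forms of degree $m$ on $\mP^n$, and set
$$B:=\End_{\mP^n}\big(\cO\oplus\cO(1)\oplus\cdots\oplus\cO(n)\big).$$
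This algebra has idempotents $e_0,\ldots,e_n$ with $e_jBe_i=S_{j-i}$. By \cite{Beilinson}, there is an equivalence $D^b(\mP^n)\simeq D^b(B)$. It sends the skyscraper sheaf at a rational point $x$ to a module $Y_x$. After choosing homogeneous coordinates for $x$, this module has a basis $v_i\in Y_xe_i$, for $0\le i\le n$, with $v_js=s(x)v_i$ for $s\in e_jBe_i$.

For an object $N$ of a triangulated category, let $\langle N\rangle_1$ consist of the direct summands of finite sums of shifts of $N$. Let $\langle N\rangle_{r+1}$ consist of the extensions of an object of $\langle N\rangle_r$ by one of $\langle N\rangle_1$. A module with an exact resolution by $r$ terms from $\add N$ belongs to $\langle N\rangle_r$. The next lemma is Rouquier's argument from \cite{RouquierDim}, which was applied to $B$ in \cite{KK, Oppermann}.

\begin{lemma}\label{LemPoint}
For each $N\in D^b(B)$ there is a rational point $x$ with $Y_x\notin\langle N\rangle_n$.
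\end{lemma}
\begin{proof}
View $N$ as an object of $D^b(\mP^n)$, and choose a rational point $x$ near which its cohomology sheaves are locally free. Over the local ring $O$ at $x$, the complex $N$ becomes a sum of shifts of free modules. So it suffices to show that the residue field $\mk$ is not in $\langle O\rangle_n$.

Call a morphism in $D^b(O)$ a ghost if it vanishes on cohomology. By induction on $r$, a composition of $r$ ghosts starting at an object of $\langle O\rangle_r$ is zero. The $n$ connecting morphisms in the minimal free resolution of $\mk$ are ghosts. Their composition is non-zero, since $\mk$ has projective dimension $n$.
\end{proof}

\subsection{Algebras of Loewy length $\ell$}

\subsubsection{}
Fix $\ell\ge2$ and take $n=2\ell-3$. In $B$ we consider the complementary idempotents
$$e:=e_0+(e_1+e_3+\cdots+e_n)\qquad\mbox{and}\qquad f:=e_2+e_4+\cdots+e_{n-1}.$$
We define
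$$R:=\left(\begin{array}{cc}eBe&D(fBe)\\0&fBf\end{array}\right),$$
which is an idempotent subalgebra of the repetitive algebra of $B$. We write $R$-modules as pairs $(X^+,X^-)$, with a structure morphism $X^+\otimes_{eBe}D(fBe)\to X^-$.

The quiver of $R$ has no oriented cycles. So the Loewy length of $e_aR$ is at most the number of vertices in its support. For $a=2m+1$, the support consists of $m+2$ vertices from $e$ and $\ell-2-m$ vertices from $f$. For even $a$ it has fewer than $\ell$ vertices. Since $eBe$ has Loewy length $\ell$, the algebra $R$ has Loewy length exactly $\ell$.

\subsubsection{}
Consider the $B$-$R$-bimodule $G:=(Be,D(fB))$, whose structure morphism sends $b\otimes\lambda$ to the functional $c\mapsto\lambda(cb)$. The $R$-module $eG\simeq eR$ is projective, and $fG\simeq D(Rf)$ is injective.

\begin{lemma}\label{LemHom}
For the $R$-module $X_x:=(Y_xe,0)$, we have $\Hom_R(G,X_x)\simeq Y_x$ as $B$-modules.
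\end{lemma}
\begin{proof}
We have $\Hom_R(G,X_x)=\Hom_{eBe}(Be,Y_xe)$. The canonical morphism from $Y_x$ to this module is bijective at the vertices in $e$. Let $a$ be a vertex in $f$. Then $a-1>0$ is a vertex in $e$ and $v_aS_1\not=0$, so the morphism is injective at $a$. It remains to show that $\Hom_{eBe}(e_aBe,Y_xe)$ has dimension at most one.

An element of this space is a family of functionals $\phi_i:S_{a-i}\to\mk$, indexed by the vertices $i<a$ in $e$. It is determined by $\phi:=\phi_{a-1}$, because $e_aBe_{a-1}=S_1$ generates $e_aBe$. Choose $w\in S_1$ with $w(x)=1$. For $u\in S_1$, the factorisations $u\cdot w^{a-1}=w\cdot uw^{a-2}$ give
$$\phi(u)\;=\;\phi_0(uw^{a-1})\;=\;\phi(w)\,u(x).$$
So $\phi$ is a multiple of evaluation at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}(i)]
Assume that some generator-cogenerator $M$ satisfies $\gldim\End_R(M)\le n+1$. By Lemma~\ref{LemAus}, every $X_x$ has a resolution by $n$ terms from $\add M$ which stays exact under $\Hom_R(M,-)$. Since $G\in\add M$, it stays exact under $\Hom_R(G,-)$. By Lemma~\ref{LemHom}, we find $Y_x\in\langle\Hom_R(G,M)\rangle_n$ for all $x$. This contradicts Lemma~\ref{LemPoint}. Hence $\repdim R\ge n+2=2\ell-1$.
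\end{proof}

\subsection{Algebras of global dimension at most three}

\subsubsection{}
Now let $n\ge1$ be arbitrary. Write $B=A/\fa$, where $A$ is the path algebra of the quiver of $B$. So $A$ is finite dimensional and hereditary. We define
$$R:=\left(\begin{array}{ccc}\mk&0&B\\0&A&DA\\0&0&A\end{array}\right),$$
with diagonal idempotents $\varepsilon_1,\varepsilon_2,\varepsilon_3$. As $\mk\times A$ is hereditary, the second syzygy in a minimal projective resolution of any module is supported at $\varepsilon_3$. Modules supported at $\varepsilon_3$ have projective dimension at most one. Hence $\gldim R\le3$.

\subsubsection{}
The injective module $I:=D(R\varepsilon_3)=(DB,A,DA)$ contains the projective module $P:=\varepsilon_2R=(0,A,DA)$. We have $\End_R(I)=A$, and this action preserves $P$. Since $\Hom_R(P,I)=I\varepsilon_2=A$, every morphism $P\to I$ is the restriction of a unique element of $A$. An element of $A$ sends $I$ into $P$ if and only if it annihilates $DB$, that is, if and only if it lies in $\fa$. Therefore
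$$\Gamma:=\End_R(P\oplus I)\;\simeq\;\left(\begin{array}{cc}A&\fa\\A&A\end{array}\right).$$
This is the ring $\scA(A,\II)$ for the $2$-system with $I_{12}=\fa$ and $I_{13}=I_{23}=0$. We denote its diagonal idempotents by $\eta_1,\eta_2$, so that $\Gamma/\Gamma\eta_1\Gamma=B$.

\begin{lemma}\label{LemStrat}
The functor $-\otimes^L_\Gamma B$ sends $D^b(\Gamma)$ to $D^b(B)$, and $Y\otimes_\Gamma^LB\simeq Y$ for all $B$-modules $Y$.
\end{lemma}
\begin{proof}
We have exact sequences of left and of right $\Gamma$-modules
$$0\to\Gamma\eta_1\otimes_A\fa\to\Gamma\eta_2\to B\to0\qquad\mbox{and}\qquad0\to\eta_1\Gamma\to\eta_2\Gamma\to B\to0.$$
The first is a projective resolution because $A$ is hereditary, which proves the first claim. The second shows that multiplication $B\otimes^L_\Gamma B\to B$ is an isomorphism, since $\eta_1B=0$. This implies the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}(ii)]
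Assume that $E:=\End_R(M)$ has global dimension less than $n$, for a generator-cogenerator $M$. Adding $P\oplus I$ to $M$ does not change the Morita class of $E$, so we can assume that $\Gamma=\eta E\eta$ for an idempotent $\eta$. Take a projective resolution with $n$ terms of the $E$-module $Y_x\otimes_\Gamma\eta E$, and multiply it by $\eta$. This shows that $Y_x\in\langle E\eta\rangle_n$ in $D^b(\Gamma)$. By Lemma~\ref{LemStrat}, we get $Y_x\in\langle E\eta\otimes^L_\Gamma B\rangle_n$ in $D^b(B)$ for all $x$. This contradicts Lemma~\ref{LemPoint}, so $\repdim R\ge n$.
\end{proof}

\begin{thebibliography}{EHIS}

\bibitem[Au]{Auslander}
M.~Auslander: Representation dimension of Artin algebras. Queen Mary College Mathematics Notes, London, 1971.

\bibitem[Be]{Beilinson}
A.~Beilinson: Coherent sheaves on $\mP^n$ and problems of linear algebra. Funct. Anal. Appl. {\bf 12} (1978), 214--216.

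\bibitem[CE]{CE}
T.~Conde, K.~Erdmann: The Ringel dual of the Auslander-Dlab-Ringel algebra. J. Algebra {\bf 504} (2018), 506--535.

\bibitem[Co]{Coulembier}
K.~Coulembier: Ringel duality and Auslander-Dlab-Ringel algebras. J. Pure Appl. Algebra {\bf 222} (2018), 3831--3848.

\bibitem[DR]{DR}
V.~Dlab, C.~M.~Ringel: Every semiprimary ring is the endomorphism ring of a projective module over a quasi-hereditary ring. Proc. Amer. Math. Soc. {\bf 107} (1989), 1--5.

\bibitem[EHIS]{EHIS}
K.~Erdmann, T.~Holm, O.~Iyama, J.~Schr\"oer: Radical embeddings and representation dimension. Adv. Math. {\bf 185} (2004), 159--177.

\bibitem[Iy]{Iyama}
O.~Iyama: Finiteness of representation dimension. Proc. Amer. Math. Soc. {\bf 131} (2003), 1011--1014.

\bibitem[KK]{KK}
H.~Krause, D.~Kussin: Rouquier's theorem on representation dimension. Contemp. Math. {\bf 406} (2006), 95--103.

\bibitem[Op]{Oppermann}
S.~Oppermann: Lower bounds for Auslander's representation dimension. Duke Math. J. {\bf 148} (2009), 211--249.

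\bibitem[Ri]{Ringel}
C.~M.~Ringel: Iyama's finiteness theorem via strongly quasi-hereditary algebras. J. Pure Appl. Algebra {\bf 214} (2010), 1687--1692.

\bibitem[Ro1]{RouquierExt}
R.~Rouquier: Representation dimension of exterior algebras. Invent. Math. {\bf 165} (2006), 357--367.

\bibitem[Ro2]{RouquierDim}
R.~Rouquier: Dimensions of triangulated categories. J. K-Theory {\bf 1} (2008), 193--256.

\end{thebibliography}

\end{document}
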